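# A LEFSCHETZ THEOREM FOR HOLOMORPHIC CURVES WITH BOUNDARY IN PROJECTIVE MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We answer the Relative Hodge Question of Harvey and Lawson for totally real boundaries in projective surfaces. Let $M$ be any smooth totally real surface in a projective surface $X$. Then

*a class in $H_2(X,M;\mathbf Z)$ is a difference of classes of holomorphic curves with boundary on $M$ if and only if it annihilates every holomorphic 2-form whose real part vanishes on $M$.*

The boundary can be prescribed up to an arbitrarily small $C^\infty$ error. It follows that, in every projective manifold, a nondegenerate closed curve is a limit of boundaries of holomorphic curves in a given relative class, modulo linear sections, exactly when the periods of that class vanish. We also show that the best constant function of a compact connected totally real $n$-manifold in $\mathbf P^n$ is computed by holomorphic discs whose boundaries lie on the manifold.

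**Table of contents.**

1. Introduction.
2. Relative Classes of Type (1,1).
3. Collars.
4. Line Bundles on the Two Halves of a Pencil.
5. The Approximation Theorem.
6. The Lefschetz Theorem for Curves with Boundary.
7. Theorems for General Projective Manifolds.
8. Projective Hulls of Totally Real Manifolds.

## 1. Introduction

The following result goes back to 1924.

**Theorem (Lefschetz).** *Let $X$ be a smooth projective surface. A class $\tau\in H_2(X;\mathbf Z)$ is represented by an algebraic 1-cycle if and only if $\int_\tau\theta=0$ for every holomorphic 2-form $\theta$.*

Harvey and Lawson asked for relative versions of this theorem. Their **Relative Hodge Question** [HL₄] asks which classes in $H_{2p}(X,M;\mathbf Z)$ are represented by holomorphic chains with boundary on a submanifold $M$. They considered $\dim M=2p-1$, where the class determines the boundary. The problem is then to decide whether one given cycle bounds [HL₁], [DH], and the answer is nonlinear. For a stable real analytic curve in $\mathbf P^n$, their criterion in [HL₃] is a lower bound on all projective linking numbers, extending the theorem of Alexander and Wermer [AW].

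We show here that when the boundary is allowed to move in a totally real surface, Hodge theory gives the only obstruction.

A **bordered curve** in $X$ is a smooth map $f:\Sigma\to X$ which is holomorphic in the interior of $\Sigma$. Here $\Sigma$ is a compact Riemann surface with smooth, possibly empty, boundary, and it need not be connected. The current $f_*[\Sigma]$ is a positive holomorphic 1-chain. The curve is **attached** to $M$ if $f(\partial\Sigma)\subset M$. We write $\Omega(X)$ for the space of holomorphic 2-forms, and $\eta\in H_2(X;\mathbf Z)$ for the class of a linear curve section of $X\subset\mathbf P^s$.

Let $M$ be a smooth totally real surface in a projective surface $X$. It need not be compact, connected, orientable or real analytic. Set
$$W=\{\theta\in\Omega(X):\ \operatorname{Re}\theta|_M=0\}.$$
For $\theta\in W$ the form $\operatorname{Re}\theta$ defines a class in $H^2(X,M;\mathbf R)$. A class in $H_2(X,M;\mathbf Z)$ is of **type (1,1)** if it annihilates all of these. Our main result is the following.

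**Theorem 6.1.** *For $\tau\in H_2(X,M;\mathbf Z)$ the following are equivalent:*

*(i) $\tau$ is of type (1,1).*

*(ii) For all large $k$, the class $\tau+k\eta$ is represented by a bordered curve attached to $M$.*

*(iii) $\tau$ is a difference of classes of bordered curves attached to $M$.*

For empty $M$ this is Lefschetz's theorem. For $M$ in general position one has $W=0$. In that case the conclusion holds for *every* relative class, including the transcendental classes of $X$, however small $M$ is. The theorem is false in dimension three (Remark 6.2).

The proof also controls the boundary. A **link** is a nonempty, smooth, embedded, oriented closed curve, possibly disconnected. Suppose a link $\gamma$ bounds an integral 2-chain $N$. For $\Gamma$ close to $\gamma$, let $N_\Gamma$ be the sum of $N$ and the thin cylinder from $\gamma$ to $\Gamma$. We call $(\gamma,N)$ a **limit of bordered curves** if every $C^\infty$-neighborhood of $\gamma$ contains a link $\Gamma$ with the following property. There is a bordered curve $f$ which maps $\partial\Sigma$ diffeomorphically onto $\Gamma$, and $f_*[\Sigma]-N_\Gamma$ is a cycle homologous to $k\eta$ for some $k\ge0$.

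A link is **nondegenerate** if no nonzero $\theta\in\Omega(X)$ satisfies $\iota_{\gamma'}\theta=0$ at all of its points. This is an open and dense condition, and it is automatic if $\Omega(X)=0$.

**Theorem 7.1.** *Let $X$ be a projective manifold of dimension $n\ge2$, and let $\gamma=\partial N$ be a nondegenerate link in $X$. Then $(\gamma,N)$ is a limit of bordered curves if and only if $\int_N\theta=0$ for all $\theta\in\Omega(X)$.*

No flexibility is assumed of $X$, which may be hyperbolic. One consequence is that the integral Hodge conjecture for 1-cycles, although false, holds up to an arbitrarily small error along a single circle (Corollary 7.3).

The projective hull theory of [HL₂] has a similar counterpart. Let $C_M$ be the best constant function of $M$, and let $\omega$ be the Fubini–Study form.

**Theorem 8.1.** *Let $M\subset\mathbf P^n$ be a compact connected smooth totally real submanifold of dimension $n$. Then*
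$$\log C_M(x)=\inf_f\int_\Delta\log\frac1{|\zeta|}\,f^*\omega ,$$
*where $f$ runs over the holomorphic discs attached to $M$ with $f(0)=x$.*

Lárusson and Sigurdsson [LS], Lawson and Wermer [LW], and Drinovec Drnovšek and Forstnerič [DF] obtained descriptions of this kind by discs with boundary *near* the set. The affine theory does not permit the boundary to lie on $M$: Alexander [A] found a totally real torus in $\mathbf C^2$ with no nonconstant attached disc.

Earlier existence theorems for attached curves use special structure. Gromov [Gr] assumes that $M$ is Lagrangian, Duval and Gayet [DG] treat tori in the 3-sphere, and Černe [Ce] treats fibred boundary conditions. The closest results known to us concern the real locus of a real variety. They are the real Lefschetz (1,1) theorem of Krasnov and the approximation theorems for loops discussed in [BW₁], and they depend on the global involution. The Runge theorems of Gournay [Go] and of Benoist and Wittenberg [BW₂] depend on rational curves.

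Our proof uses three known ideas. The first is the method of Poincaré and Lefschetz, which studies a curve through the Jacobians of a pencil. The second is the gluing of sprays from Oka theory [F]. The third is to correct a rational approximation by a small holomorphic term, as in [BW₂]. In §8 we insert many small rational curves, an idea which Gournay [Go] adapted from Donaldson [Do].

**Remark.** We obtain no sharp bound on the integer $k$, that is, on the mass. The cone of classes of attached curves is therefore not determined here. Nor do we address the stability conjectures of [HL₃].

**Note.** As in [HL₃], $d^C=\frac{i}{2\pi}(\bar\partial-\partial)$ and $\omega=dd^C\log\|Z\|$. We use the following regularity theorem [Ch] several times. If a holomorphic map from one side of a circle is continuous up to the circle and sends it into a smooth totally real manifold, then it is smooth up to the circle.

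## 2. Relative Classes of Type (1,1)

In §§2–6, $X$ is a projective surface and $M\subset X$ is a nonempty smooth totally real surface, unless stated otherwise. Write $\Omega=\Omega(X)$. The expression $\operatorname{Re}\lambda(\theta)$ is a perfect real pairing between $\Omega^*$ and $\Omega$. Let $V\subset\Omega^*$ be the annihilator of $W$.

The **period** of a 2-chain $N$ is the functional $\operatorname{per}(N)\in\Omega^*$ given by $\theta\mapsto\int_N\theta$. Chains in $M$ have periods in $V$. If $\partial N=\gamma$, the derivative of $\Gamma\mapsto\operatorname{per}(N_\Gamma)$ at $\gamma$, in the direction of a vector field $v$ along $\gamma$, is
$$I_\gamma(v):\ \theta\longmapsto\int_\gamma\iota_v\theta .$$

For $x\in M$ let $\varepsilon_x\in V$ be evaluation on a basis of $T_xM$. As $x$ runs over any dense subset of $M$, these functionals span $V$, since their common annihilator is $W$.

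**Definition 2.1.** A link $\gamma\subset M$ is **regular** if the $\varepsilon_x$ with $x\in\gamma$ span $V$.

This is an open condition. Taking annihilators gives, for regular $\gamma$,
$$\{I_\gamma(v):v\text{ tangent to }M\}=V,\qquad \{I_\gamma(v):v\text{ arbitrary}\}=\Omega^*. \tag{2.1}$$
For the second equality, suppose $\theta$ vanishes at all points of $\gamma$. Then $\theta$ and $i\theta$ both lie in $W$, so $\theta|_M=0$. Since $M$ is totally real, $\theta$ vanishes at all points of $M$, and so $\theta=0$.

**Proposition 2.2.** *Every class $\tau$ of type (1,1) is represented by a chain $N$ such that $\partial N$ is a regular link in $M$ and $\operatorname{per}(N)=0$.*

**Proof.** Represent $\partial\tau\in H_1(M;\mathbf Z)$ by disjoint embedded circles. After adding small circles through suitable points we obtain a regular link $\gamma_0$. Let $N_0$ represent $\tau$, with $\partial N_0=\gamma_0$. By hypothesis $p=\operatorname{per}(N_0)$ lies in $V$.

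Choose $x_1,\dots,x_l\in M-\gamma_0$ so that the $\varepsilon_{x_i}$ form a basis of $V$. Let $B_i(s)\subset M$ be the coordinate disc of radius $s$ about $x_i$, and set
$$\Phi(s_1,\dots,s_l)=\sum_i\operatorname{per}(B_i(s_i))\in V.$$
With the $\varepsilon_{x_i}$ normalized by the coordinates, $\partial\Phi/\partial s_i=2\pi s_i(\varepsilon_{x_i}+O(s_i))$. Hence $\Phi$ is a local diffeomorphism where all $s_i$ are small and positive.

For a large integer $m$, the equation $\Phi(s')=\Phi(s)-p/m$ therefore defines a local diffeomorphism $s\mapsto s'$ on a nonempty open set. The chain $\sum_i\big(B_i(s_i')-B_i(s_i)\big)$ lies in $M$ and has period $-p/m$. Choose $m$ of these chains successively, with $s$ generic, so that no circle occurs in two of them. Adding them to $N_0$ gives $N$. ∎

## 3. Collars

We begin with coordinates near a link. In the first lemma $X$ may have any dimension $n\ge2$.

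**Lemma 3.1.** *Let $\gamma\subset X$ be a link, and let $v$ be a vector field along $\gamma$ which is nowhere in $\mathbf C\gamma'$. There are rational functions $t,w_2,\dots,w_n$, forming a coordinate system on a neighborhood of $\gamma$, such that:*

*(a) $t$ defines a Lefschetz pencil, and it maps $\gamma$ diffeomorphically onto the oriented boundary of a union of discs in $\mathbf C$ with disjoint closures.*

*(b) $\partial/\partial w_2$ is as close as desired to $v$ modulo $\mathbf C\gamma'$.*

**Proof.** The link lies in an affine chart with coordinates $z_j$. It is rationally convex, because every other point lies on a hyperplane missing $\gamma$. Functions holomorphic near $\gamma$ are $C^1$-dense in $C^\infty(\gamma)$ by [HW]. By the Oka–Weil theorem [S], so are the rational functions without poles on $\gamma$. This gives $t=F_0/F_1$ with the required image. A small perturbation of the forms $F_0,F_1$ makes the pencil Lefschetz.

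Along $\gamma$, choose a frame of $\ker dt$ whose first vector is congruent to $v$ modulo $\mathbf C\gamma'$. Write the dual frame as $\sum_ja_{ij}\,dz_j$ with $a_{ij}\in C^\infty(\gamma)$. Approximate $a_{ij}$ uniformly by rational functions $r_{ij}(t)$, and put $w_i=\sum_jr_{ij}(t)z_j$. ∎

We return to $n=2$ and write $w=w_2$.

Fix an integer $r\ge2$. Let $S\subset\mathbf C$ be the boundary of a finite union $D_+$ of smooth discs with disjoint closures, and put $D_-=\mathbf P^1-\overline D_+$. Let $\mathcal H(S)$ be the Sobolev space $W^{r,2}(S)$. Let $\mathcal H_\pm(S)$ be the subspaces of boundary values of functions holomorphic on $D_\pm$. We need three standard facts.

- Smooth maps act smoothly on $\mathcal H$ by composition.
- The Cauchy integral gives bounded projections $\Pi_\pm$ into $\mathcal H_\pm$, with $\Pi_++\Pi_-=I$. Their commutators with smooth matrix functions are compact.
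- Let $\chi$ be a polynomial with exactly one zero in each disc and no other zeros. Then the functions $p/\chi^m$, with $p$ a polynomial and $m\ge0$, are dense in $\mathcal H$.

Parametrize $\gamma$ by a disjoint union $\mathbf T$ of unit circles with coordinate $\zeta$, and use the same notation on each circle. In the coordinates $(t,w)$, nearby links are elements of $\mathcal H(\mathbf T)^2$. Put
$$\mathcal E_m=\zeta^{-m}\mathcal H_+(\mathbf T)^2.$$
Let $\nu$ be the normal bundle of $M$ along $\gamma$, and fix a real projection $\operatorname{pr}:\Omega^*\to V$.

**Lemma 3.2.** *If $\gamma\subset M$ is regular, then for large $m$ the map*
$$\mathcal E_m\to\mathcal H(\nu)\oplus V,\qquad e\mapsto(e\bmod TM,\ \operatorname{pr}I_\gamma(e))$$
*is surjective.*

**Proof.** Let $\sigma(\zeta)$ be the antilinear involution of $\mathbf C^2$ which fixes $T_{\gamma(\zeta)}M$. Identify $\nu$ with $iTM$ by the projection $\frac12(1-\sigma)$. Modulo compact operators we have $\sigma\Pi_+\equiv\Pi_-\sigma$. For $y$ with $\sigma y=-y$ this gives
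$$\tfrac12(1-\sigma)(2\Pi_+y)\equiv\Pi_+y+\Pi_-y=y .$$
So the image of each $\mathcal E_m$ is closed and has finite codimension. These images increase with $m$, and hence are eventually constant. The union of the $\mathcal E_m$ is dense in $\mathcal H(\mathbf T)^2$, and on that space the map is onto by (2.1). ∎

Choose a smooth map $\rho(\zeta,x)\in\nu_\zeta$, defined for $x$ near $\gamma(\zeta)$, which vanishes exactly when $x\in M$ and whose derivative at $\gamma(\zeta)$ is the normal projection. A nearby link $\ell$ lies in $M$ exactly when $\rho(\ell)=0$.

**Proposition 3.3.** *Let $\gamma=\partial N$ be a regular link in $M$ with $\operatorname{per}(N)=0$. Arbitrarily close to $\gamma$ there is a smooth regular link $\ell\subset M$ with $\operatorname{per}(N_\ell)=0$, whose parametrization extends holomorphically to the punctured unit discs as a map into $\mathbf C^2$.*

**Proof.** The map $F(\ell)=(\rho(\ell),\operatorname{pr}\operatorname{per}(N_\ell))$ vanishes at $\gamma$. By Lemma 3.2 its derivative is surjective on $\mathcal E_m$. Let $\ell_0$ be a Laurent polynomial close to $\gamma$. The implicit function theorem gives a small $e\in\mathcal E_m$ with $F(\ell_0+e)=0$.

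The link $\ell=\ell_0+e$ lies in $M$, and so it is smooth. The cylinder from $\gamma$ to $\ell$ can be deformed into $M$. Hence $\operatorname{per}(N_\ell)$ lies in $V$, and it is zero. ∎

From now on we replace $\gamma$ by this link, and call the extension $\varphi_0=(\psi_0,G_0)$. For small $\delta$, the map $\psi_0$ embeds the annuli $1-\delta\le|\zeta|\le1$. Their image under $\varphi_0$ is a complex curve $A\subset X$ with outer boundary $\gamma$, which we call the **collar**. Put
$$S=\psi_0\{|\zeta|=1-\delta/2\},$$
with $\delta$ chosen so that $S$ contains no critical value of the pencil. This $S$ determines $D_\pm$, and $t(\gamma)\subset D_-$.

We now deform the collar. For small $q\in\mathcal H_-(S)$ and $e\in\mathcal E_m$, write $(\psi,G)=\varphi_0+e$ and consider the map $(\psi,\,G+q\circ\psi)$. Over the region between $S$ and $\psi(\mathbf T)$ its image is the graph of
$$P_{q,e}=G\circ\psi^{-1}+q .$$
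Let $\ell_{q,e}$ be the outer boundary of this graph. Both $\ell_{q,e}\in\mathcal H(\mathbf T)^2$ and $P_{q,e}|_S\in\mathcal H(S)$ depend smoothly on $(q,e)$. Indeed, in each composition the outer function is evaluated in the interior of its domain of holomorphy.

By Lemma 3.2, for large $m$ the set
$$\mathcal M=\{(q,e):\rho(\ell_{q,e})=0\}$$
is a real Hilbert manifold near $0$. By (2.1) we may also assume that $\mathcal E_m$ contains a finite-dimensional real subspace $U$ which $I_\gamma$ maps isomorphically onto a complement of $V$.

Set $\mathcal C=\mathcal M\times U$. For small $c=((q,e),u)\in\mathcal C$, let $A_c$, $P_c$ and $\ell_c$ be the graph, the function and the outer boundary belonging to $(q,e+u)$. A dot denotes the derivative at $c=0$.

**Proposition 3.4.**

*(a) There is a bounded real linear map $\mathcal H_-(S)\to T_0\mathcal C$, $q\mapsto\dot c$, such that $q\mapsto\dot P|_S-q$ is compact.*

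*(b) The map sending $\dot c\in T_0\mathcal C$ to the functional $\theta\mapsto\int_{A\cap t^{-1}(S)}\iota_{\dot P\partial_w}\theta$ is onto $\Omega^*$.*

*(c) If $c$ is small and $\operatorname{per}(N_{\ell_c})=0$, then $\ell_c\subset M$.*

**Proof.** (a) By Lemma 3.2 we can choose $e$ as a bounded linear function of $q$ so that $(q,e)\in T_0\mathcal M$. Then $\dot P-q$ is holomorphic on a fixed neighborhood of $S$, with bounds in terms of $\|q\|$.

(b) The variation of the parametrized collar is a holomorphic vector field $\dot\varphi$ along $A\cap t^{-1}(D_-)$. It differs from $\dot P\partial_w$ by a vector tangent to $A$. The form $\iota_{\dot\varphi}\theta$ restricts to a holomorphic 1-form there. By Stokes' theorem, the functional in (b) therefore equals $I_\gamma(\dot\ell)$. The directions in $T_0\mathcal M$ give all of $V$ by Lemma 3.2, and $U$ gives a complement.

(c) Fix $(q,e)\in\mathcal M$. The map $u\mapsto\operatorname{per}(N_{\ell_c})\bmod V$ vanishes at $u=0$, and its derivative is close to a fixed isomorphism. It is thus injective on a fixed neighborhood of $0$. So $u=0$. ∎

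## 4. Line Bundles on the Two Halves of a Pencil

Let $Y$ be the blow-up of $X$ at the base points of the pencil, and let $\pi:Y\to\mathbf P^1$ be the morphism induced by $t$. Its fibres $Y_t$ are connected and reduced, of arithmetic genus $g$. Their image in $X$ has class $d\eta$, where $d$ is the degree of $F_0$ and $F_1$. We identify $\Omega(Y)$ with $\Omega$. After moving $N$ off the base points, we regard $A$ and $N$ as lying in $Y$.

Let $D'_\pm$ be small open neighborhoods of $\overline D_\pm$. Put
$$Y_\pm=\pi^{-1}(D'_\pm),\qquad A_-=A\cap\pi^{-1}(\overline D_-).$$
Wherever $A$ is a divisor, $f_A$ denotes the canonical section of $\mathcal O(A)$. The vanishing of the periods is used in the next statement.

**Proposition 4.1.** *There are holomorphic line bundles $E_\pm$ on $Y_\pm$ and an isomorphism $E_+\cong E_-\otimes\mathcal O(A)$ on $Y_+\cap Y_-$ with the following property. Let $s_\pm$ be smooth sections over $\pi^{-1}(\overline D_\pm)$, transverse to zero, with $s_+=f_As_-$ over $S$. Then the sum of their zero sets and $A_-$ is a chain with boundary $\gamma$ which is homologous to $N$.*

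**Proof.** By the duality $H_2(Y,\gamma;\mathbf Z)\cong H^2(Y-\gamma;\mathbf Z)$, the chain $N$ determines a smooth line bundle $E$ on $Y-\gamma$.

Let $O$ be a thin tubular neighborhood of the closure of $A\cap Y_-$. Then $A\cap O$ is a divisor in $O-\gamma$. Each component of $O-\gamma$ is homotopy equivalent to $S^1\times S^2$. The bundles $E$ and $\mathcal O(A)$ have the same degree on the spheres linking $\gamma$, so they are smoothly isomorphic on $O-\gamma$.

After shrinking $O$, choose a connection $\nabla$ on $E$ whose $(0,1)$-part agrees on $O-\gamma$ with the $\bar\partial$-operator of $\mathcal O(A)$. Choose also a section $s$, transverse to zero, which equals $f_A$ there. Its zero set $Z$ has boundary $\gamma$ and is homologous to $N$.

Let $R$ be the curvature of $\nabla$. As currents on $Y-\gamma$,
$$d(\nabla s/s)=R+2\pi i[Z].$$
Wedge this with $\theta\in\Omega$. The current $(\nabla s/s)\wedge\theta$ vanishes on $O-\gamma$, as does $R^{0,2}$. Integration gives
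$$\int_YR^{0,2}\wedge\theta=-2\pi i\int_Z\theta=0 .$$
By Serre duality, $R^{0,2}=\bar\partial\beta$ for a smooth $(0,1)$-form $\beta$ on all of $Y$.

The operator $\nabla^{0,1}-\beta$ is integrable, and so it makes $E$ holomorphic. On $O-\gamma$ we have $E=\mathcal O(A)\otimes E_0$, where $E_0$ is the holomorphic line bundle on all of $O$ defined by $\bar\partial-\beta$. Let $E_+$ be the restriction of $E$ to $Y_+$. Let $E_-$ be $E\otimes\mathcal O(-A)$, extended across $\gamma$ by $E_0$.

Finally, $s_+$ and $f_As_-$ together form a section of $E$. Its zero chain is dual to $c_1(E)$. ∎

Replace $N$ by $N+k_0\eta$, and $E_\pm$ by $E_\pm\otimes\mathcal O_X(k_0)$. For large $k_0$ both bundles have degree at least $2g+1$ on the fibres over $S$. They are then very ample and have no $H^1$ on these fibres.

We next let the bundles vary. The sheaf $\mathfrak g=R^1\pi_*\mathcal O_Y$ is a vector bundle of rank $g$, with fibres $H^1(Y_t,\mathcal O)$. It is trivial over the open Riemann surfaces $D'_\pm$. Choose frames
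$$e^\pm_1,\dots,e^\pm_g\in H^0(D'_\pm,\mathfrak g)=H^1(Y_\pm,\mathcal O),$$
and represent them by Čech cocycles. Multiplying the transition functions of $E_\pm$ by $\exp\sum_i\xi_ie_i^\pm$ gives a line bundle $\mathbf E_\pm$ on $Y_\pm\times\mathbf C^g$.

The direct image of $\mathbf E_\pm$ on the Stein manifold $D'_\pm\times\mathbf C^g$ is coherent. By Cartan's Theorem A and base change, there are global sections $\sigma^\pm_1,\dots,\sigma^\pm_b$ of $\mathbf E_\pm$ whose restrictions to $Y_t\times\{0\}$ span $H^0(Y_t,E_\pm)$ for every $t\in S$. For $a\in\mathbf C^b$ we write
$$Z_\pm(t;a,\xi)=\operatorname{Div}\Big(\sum_ia_i\,\sigma_i^\pm(\cdot,\xi)\Big|_{Y_t}\Big).$$

Suppose that $\xi$ is a holomorphic function on $D_\pm$ and that $a$ is a meromorphic one. Then
$$s_\pm(x)=\sum_ia_i(\pi x)\,\sigma_i^\pm(x,\xi(\pi x)) \tag{4.1}$$
is a meromorphic section of a holomorphic line bundle on $\pi^{-1}(D_\pm)$. Its poles lie in fibres of $\pi$.

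## 5. The Approximation Theorem

**Theorem 5.1.** *Let $\gamma=\partial N$ be a regular link in $M$ with $\operatorname{per}(N)=0$. Then $(\gamma,N)$ is a limit of bordered curves attached to $M$.*

Since $r$ is arbitrary, it suffices to approximate in $W^{r,2}$. We may therefore assume that we are in the situation of §§3–4. We shall find two sections (4.1) whose divisors along $S$ differ by exactly one deformed collar.

Choose a smooth map $a^0_-:S\to\mathbf C^b$ such that each divisor $Z_-(t;a_-^0(t),0)$ is reduced and misses $A$. This is possible by general position: in each fibre the excluded coefficients form a proper algebraic subset, and $S$ has real dimension one. Let $s^0_-$ be the corresponding section over $S$. Choose a smooth $a_+^0$ whose section is $s^0_+=f_As_-^0$.

The zero set $\widetilde S$ of $s_+^0$ is an unbranched covering of $S$. Define a complex vector bundle on $S$ by
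$$\mathcal T_t=\bigoplus_{x\in\widetilde S\cap Y_t}T_xY_t=\mathcal T^-_t\oplus\mathbf C\,\partial_w .$$
The last summand belongs to the point of $A$. Choose holomorphic coordinates on the fibres, centered at the points of $\widetilde S$ and depending smoothly on those points. They identify divisors near $\widetilde S\cap Y_t$ with vectors in $\mathcal T_t$.

For $a_\pm\in\mathcal H(S)^b$ near $a_\pm^0$, and for small $\xi_\pm\in\mathcal H_\pm(S)^g$ and $c\in\mathcal C$, put
$$\Psi(t)=Z_+(t;a_+(t),\xi_+(t))-\big[Z_-(t;a_-(t),\xi_-(t))+A_c\cap Y_t\big].$$
Here the bracket is a sum of divisors, and the difference is taken in $\mathcal T_t$. This defines a smooth map with values in $\mathcal H(S,\mathcal T)$. It vanishes at the base point $a_\pm=a^0_\pm$, $\xi_\pm=0$, $c=0$.

**Proposition 5.2.** *For large $m$, the derivative of $\Psi$ at the base point is surjective when the variations of $a_\pm$ are restricted to*
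$$\dot a_+\in\chi^{-m}\mathcal H_+^b,\qquad \dot a_-\in\mathcal H_-^b .$$

**Proof.** The derivative is
$$R_+(\dot a_+,\dot\xi_+)-R_-(\dot a_-,\dot\xi_-)-\dot P\,\partial_w,$$
where $R_+:\mathbf C^{b+g}\to\mathcal T$ and $R_-:\mathbf C^{b+g}\to\mathcal T^-$ are smooth complex bundle maps.

Let $\alpha:\mathcal T\to\mathfrak g$ be the differential of the Abel map $D\mapsto\mathcal O(D)$. Its kernel is the tangent space to the complete linear system. Thus
$$\ker\alpha=R_+(\mathbf C^b\times0),\qquad \ker\alpha|_{\mathcal T^-}=R_-(\mathbf C^b\times 0),\qquad \alpha R_\pm(0,\xi)=\sum_i\xi_ie_i^\pm . \tag{5.1}$$
In particular $R_+$ is onto $\mathcal T$, and so is $R'=R_-\oplus\partial_w$.

*Step 1. The image is closed and has finite codimension.* Trivialize $\mathcal T$, and choose smooth right inverses $Q_+$ of $R_+$ and $Q'$ of $R'$. Given $y\in\mathcal H(S,\mathcal T)$, take
$$(\dot a_+,\dot\xi_+)=\Pi_+Q_+y,\qquad(\dot a_-,\dot\xi_-,q)=-\Pi_-Q'y,$$
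and take $\dot c$ from Proposition 3.4(a). Modulo compact operators, the resulting variation is
$$R_+\Pi_+Q_+y+R'\Pi_-Q'y\equiv\Pi_+y+\Pi_-y=y .$$

*Step 2. For large $m$ the image contains every section of $\ker\alpha$.* By Step 1 the images are eventually constant in $m$. The union of the spaces $\chi^{-m}\mathcal H_+$ is dense in $\mathcal H$. So the claim follows from (5.1).

*Step 3. The image contains the kernel of the map*
$$J:\mathcal H(S,\mathcal T)\to\Omega^*,\qquad J(y)(\theta)=\int_{\widetilde S}\iota_y\theta .$$
Near $\pi^{-1}(S)$ write $\theta=\theta_t\wedge dt$, where $\theta_t$ is a holomorphic 1-form on $Y_t$. By the infinitesimal form of Abel's theorem, the Serre pairing $\langle\alpha(y),\theta_t\rangle$ is a fixed nonzero multiple of $\sum_x\theta_t(y_x)$. By relative duality $\mathfrak g^*=\pi_*K_{Y/\mathbf P^1}$, and hence
$$H^0(\mathbf P^1,\mathfrak g^*\otimes K_{\mathbf P^1})=\Omega .$$

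So $J(y)=0$ means that the section $\alpha(y)$ of $\mathfrak g|_S$ has zero integral against all global sections of $\mathfrak g^*\otimes K_{\mathbf P^1}$. Such a section is a difference of boundary values of holomorphic sections of $\mathfrak g$ over $D_+$ and $D_-$. This is Serre duality on $\mathbf P^1$; one verifies it by splitting $\mathfrak g$ into line bundles and using the Cauchy integral.

By (5.1) there are therefore $\dot\xi_\pm\in\mathcal H_\pm^g$ such that
$$y-R_+(0,\dot\xi_+)+R_-(0,\dot\xi_-)$$
is a section of $\ker\alpha$. Now apply Step 2.

*Step 4.* By Proposition 3.4(b), $J$ maps the image onto $\Omega^*$. Together with Step 3, this proves surjectivity. ∎

**Proof of Theorem 5.1.** Fix $m$ as in Proposition 5.2. Choose rational functions $\hat a_\pm$ close to $a^0_\pm$ in $\mathcal H(S)^b$. The implicit function theorem gives a solution of $\Psi=0$ with
$$a_+-\hat a_+\in\chi^{-m}\mathcal H_+^b,\qquad a_--\hat a_-\in\mathcal H_-^b .$$
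The solution tends to the base point as $\hat a_\pm\to a^0_\pm$. The degrees of $\hat a_\pm$ play no role, because $\Psi$ involves only values on $S$.

The functions $a_\pm$ are meromorphic on $D_\pm$. Let $C_\pm$ be the divisors of the corresponding sections (4.1). Near $\pi^{-1}(S)$ they consist of disjoint holomorphic graphs which are continuous up to $S$. The equation $\Psi=0$ says that the sheets of $C_+$ have the same boundary values as those of $C_-+A_c$. By Morera's theorem the sheets continue one another. Hence
$$C=C_++C_-+A_c$$
is a holomorphic chain with boundary $\ell_c$. Its negative components lie in fibres of $\pi$.

We claim that $C$ is homologous to $N_{\ell_c}$. Extend $s^0_\pm$ to smooth sections over $\pi^{-1}(\overline D_\pm)$ which are transverse to zero. Let $C^0$ be the chain furnished by Proposition 4.1, which is homologous to $N$. Let $O'$ be a tubular neighborhood of $\widetilde S$ in $\pi^{-1}(S)$.

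The bundles $\mathbf E_\pm$ are smoothly trivial in the $\xi$-direction. So $s_\pm$ may be viewed as sections of the topological bundles $E_\pm$, with poles along fibres. Over $S$ they are uniformly close to $s^0_\pm$, and hence homotopic to $s_\pm^0$ through sections which vanish only in $O'$. It follows that $C_\pm$ and the zero set of $s^0_\pm$ represent the same relative Euler class in $H_2(\pi^{-1}(\overline D_\pm),O')$.

Likewise $A_c-A_-$ is homologous, modulo $O'$, to the cylinder from $\gamma$ to $\ell_c$. Thus the cycle
$$C-C^0-(\text{cylinder})$$
vanishes in $H_2(Y,O')$. Since $O'$ retracts to a union of circles, $H_2(O')=0$, and the cycle vanishes in $H_2(Y)$. This proves the claim.

Holomorphic 2-forms vanish on $C$, so $\operatorname{per}(N_{\ell_c})=0$. By Proposition 3.4(c), the link $\ell_c$ lies in $M$. The collar $A_c$ is therefore smooth up to $\ell_c$.

Add fibres of $\pi$ to $C$ until it becomes positive. Normalize its components, repeating each according to its multiplicity, and project to $X$. The result is a bordered curve with boundary $\ell_c$. Each added fibre contributes $d\eta$ to its class. ∎

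## 6. The Lefschetz Theorem for Curves with Boundary

**Theorem 6.1.** *Let $M$ be a smooth totally real surface in a projective surface $X$, and let $\tau\in H_2(X,M;\mathbf Z)$. The following are equivalent:*

*(i) $\tau$ is of type (1,1).*

*(ii) For all large $k$, the class $\tau+k\eta$ is represented by a bordered curve attached to $M$.*

*(iii) $\tau$ is a difference of classes of bordered curves attached to $M$.*

**Proof.** Clearly (ii) implies (iii). Since holomorphic 2-forms vanish on holomorphic curves, (iii) implies (i).

Assume (i), and choose $N$ by Proposition 2.2. If $\Gamma\subset M$ is close to $\partial N$, then $N_\Gamma$ still represents $\tau$. Theorem 5.1 gives (ii) for one value of $k$. Adding hyperplane sections gives all larger values. ∎

**Remark 6.2. (Failure in dimension three.)** By a theorem of Kollár [K], every curve on a very general hypersurface $X\subset\mathbf P^4$ of degree $125$ has degree divisible by $5$. This applies when the coefficients are real and algebraically independent, since all hypersurfaces with algebraically independent coefficients are conjugate under $\operatorname{Aut}(\mathbf C)$.

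For such an $X$, the real locus $M=X(\mathbf R)$ is a nonempty totally real 3-manifold, and $\Omega(X)=0$. The form $\omega$ vanishes on $M$. By Schwarz reflection, a bordered curve attached to $M$ doubles to an algebraic curve, so twice its $\omega$-area is divisible by $5$. But $H_2(X;\mathbf Z)$ contains a class of area $1$. That class satisfies (i) and violates (iii).

## 7. Theorems for General Projective Manifolds

**Theorem 7.1.** *Let $X$ be a projective manifold of dimension $n\ge2$, and let $\gamma=\partial N$ be a nondegenerate link. Then $(\gamma,N)$ is a limit of bordered curves if and only if $\operatorname{per}(N)=0$.*

We shall reduce to a surface $Y\subset X$. This surface carries additional 2-forms, and the next lemma allows us to remove their periods.

**Lemma 7.2.** *Let $X'\subset\mathbf P^s$ be a smooth threefold, and let $Y\subset X'$ be a smooth hypersurface section of degree $d$. Put*
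$$\Lambda=\ker\{H_2(Y;\mathbf Z)\to H_2(X';\mathbf Z)\}.$$
*For $Y$ outside a meagre set, $\operatorname{per}(\Lambda)$ is dense in the annihilator of $\Omega(X')$ in $\Omega(Y)^*$.*

**Proof.** We use the Lefschetz theory in [V, Chs. 2–3]. There is an orthogonal decomposition of rational Hodge structures
$$H^2(Y)=H^2(X')\oplus H^2_{\rm van}.$$
The second summand is dual to $\Lambda\otimes\mathbf Q$. It is spanned by vanishing cycles and is irreducible under monodromy.

If density fails, there is a nonzero $\theta\in H^{2,0}_{\rm van}$ with $\operatorname{Re}\int_\lambda\theta\in\mathbf Z$ for all $\lambda\in\Lambda$. Then $\operatorname{Re}\theta$ is a nonzero rational class in $H^2_{\rm van}$ whose $(1,1)$-part is zero.

For a fixed flat rational class, the vanishing of the $(1,1)$-part is a real analytic condition on the universal cover of the space of smooth sections. Suppose it held everywhere for some nonzero class. By irreducibility, $H^2_{\rm van}$ would then have no $(1,1)$-part, and its intersection form would be positive definite. This is impossible, because a vanishing cycle has square $-2$. So each of these countably many conditions defines a nowhere dense set. ∎

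**Proof of Theorem 7.1.** Necessity is clear, since $\operatorname{per}(N_\Gamma)=0$ for the approximating links $\Gamma$.

Suppose that $\operatorname{per}(N)=0$. By nondegeneracy there are distinct points $x_i\in\gamma$ and vectors $v_i\notin\mathbf C\gamma'(x_i)$ such that the functionals $\theta\mapsto\theta(v_i,\gamma'(x_i))$ span $\Omega(X)^*$ over $\mathbf R$. Extend the $v_i$ to a field $v$ along $\gamma$ which is nowhere in $\mathbf C\gamma'$.

If $n=2$, let $M$ be a thin strip about $\gamma$ tangent to $\gamma'$ and $v$. It is totally real, it has $W=0$, and $\gamma$ is regular in it. Theorem 5.1 applies.

Let $n\ge3$. In the coordinates of Lemma 3.1, $\gamma$ is a graph $w_i=g_i(t)$ over $t(\gamma)$. Using bump functions near the $x_i$, choose a finite-dimensional real space $\mathcal V$ of variations of $g_2$ which $I_\gamma$ maps onto $\Omega(X)^*$. We arrange that these variations all vanish on some arc $\gamma_0\subset\gamma$.

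For $i\ge3$, approximate $g_i$ in $C^r$ by rational functions $R_i(t)$. Write $w_i-R_i(t)=F_i/F$, with forms of a common degree $d$ and with $F$ nonzero on the part of the chart over $t(\gamma)$. Perturb the $F_i$ very slightly, so that
$$X'=X\cap\{F_3=\dots=F_{n-1}=0\},\qquad Y=X'\cap\{F_n=0\}$$
are smooth and satisfy the conclusion of Lemma 7.2. (For $n=3$ take $X'=X$.) By the Lefschetz hyperplane theorem, $X'$ and $X$ have the same $H_2$ and the same holomorphic 2-forms.

The surface $Y$ contains a graph $w_i=R_i(t)+\epsilon_i(t,w_2)$, $i\ge3$. It is defined for $t$ near $t(\gamma)$ and for $w_2$ within a fixed distance of $g_2(t)$, and the $\epsilon_i$ are as small as we please in $C^r$. So functions $w_2(t)$ near $g_2$ parametrize links in $Y$ near $\gamma$.

First change $g_2$ slightly on $\gamma_0$, so that the link becomes nondegenerate in $Y$. This is possible because a nonzero element of $\Omega(Y)$ cannot vanish on a piece of real hypersurface. Next add an element of $\mathcal V$ so that the periods of the forms in $\Omega(X)$ vanish again. This is possible because the period map on $\mathcal V$ is $C^1$-close to a fixed submersion which vanishes at $0$. We obtain a nondegenerate link $\gamma_1\subset Y$, as close to $\gamma$ as we please, such that $N_{\gamma_1}$ has zero periods in $X$.

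The map $H_1(Y)\to H_1(X)$ is bijective and $H_2(Y)\to H_2(X)$ is onto. Hence $\gamma_1$ bounds a chain $N'\subset Y$ which is homologous in $X$ to $N_{\gamma_1}$. Its period in $\Omega(Y)^*$ annihilates $\Omega(X)$.

Since $\gamma_1$ is nondegenerate in $Y$, the periods of the chains $N'_\Gamma$, for $\Gamma\subset Y$ near $\gamma_1$, fill a neighborhood of $\operatorname{per}(N')$. By Lemma 7.2 there are $\lambda\in\Lambda$ and a nondegenerate link $\gamma_2\subset Y$, arbitrarily close to $\gamma_1$, with
$$\operatorname{per}(N'_{\gamma_2}+\lambda)=0\quad\text{in }\Omega(Y)^*.$$
Now apply the case $n=2$ in $Y$. In $H_2(X;\mathbf Z)$ the class $\lambda$ is zero, and a hyperplane section of $Y$ has class $d^{n-2}\eta$. ∎

**Corollary 7.3.** *Let $\tau\in H_2(X;\mathbf Z)$ be an integral Hodge class, possibly torsion. Let $\Delta\subset X$ be an embedded closed holomorphic disc with nondegenerate boundary. Then there are bordered curves $C$, each bounded by a single circle arbitrarily $C^\infty$-close to $\partial\Delta$, such that*
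$$C-\Delta-(\text{the thin cylinder from }\partial\Delta\text{ to }\partial C)$$
*represents $\tau+k\eta$ for some $k\ge0$.*

**Proof.** Apply Theorem 7.1 to $N=\Delta+\tau$. ∎

The cylinder cannot be removed. If $\partial C=\partial\Delta$, then $C-\Delta$ is an algebraic cycle by [HS]. For a generator $\tau$ in Kollár's example this is impossible.

## 8. Projective Hulls of Totally Real Manifolds

Recall from [HL₂] that the **best constant** $C_M(x)$ of a compact set $M\subset\mathbf P^n$ is the least $C\le\infty$ such that
$$\|\sigma(x)\|\le C^d\sup_M\|\sigma\|\qquad\text{for all }\sigma\in H^0(\mathbf P^n,\mathcal O(d)),\ d>0.$$
Let $S(M)$ be the preimage of $M$ in the unit sphere of $\mathbf C^{n+1}$. The polynomial hull of $S(M)$ meets the line over $x$ in the disc of radius $1/C_M(x)$. In this section $\Delta$ is the unit disc and $\mathbf T=\partial\Delta$.

**Theorem 8.1.** *Let $M\subset\mathbf P^n$ be a compact connected smooth totally real submanifold of dimension $n$. Then*
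$$\log C_M(x)=\inf_f\int_\Delta\log\frac1{|\zeta|}\,f^*\omega, \tag{8.1}$$
*over all holomorphic discs $f$ attached to $M$ with $f(0)=x$.*

*If $M\subset\mathbf C^n$ and $x\in\mathbf C^n$, then the Siciak extremal function satisfies*
$$V_M(x)=\inf_f\sum_{f(\zeta)\notin\mathbf C^n}\log\frac1{|\zeta|} \tag{8.2}$$
*over the same discs, where the poles are counted with multiplicity.*

Thus $x$ lies in the polynomial hull of $M$ exactly when it is the center of attached discs for which the sum in (8.2) is arbitrarily small. The proof rests on the following proposition. Its essential feature is that $\delta$ does not depend on the loop.

**Proposition 8.2.** *Let $M\subset\mathbf C^n$ be a compact smooth totally real $n$-manifold, and let $0<a<1$. Put*
$$B=\frac{\zeta^m+a}{1+a\zeta^m}.$$
*There is a $\delta>0$, depending only on $M$ and $a$, with the following property. Let $f_0:\mathbf T\to\mathbf C^n$ be a smooth loop within distance $\delta$ of $M$. Then for all large $m$ there is a map $h$, holomorphic on $\Delta$ and continuous on $\overline\Delta$, such that $h(0)=0$ and $(f_0+h/B)(\mathbf T)\subset M$.*

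**Proof.** Give the Hölder space $C^{1/2}(\mathbf T)$ the norm
$$\|y\|=\sup|y|+m^{-1/2}[y]_{1/2}.$$
This is the usual Hölder norm in the variable $m\arg\zeta$. The norms of $B$ and $\bar B$ are bounded independently of $m$. The norm of a fixed smooth function tends to its supremum as $m\to\infty$. Below, $K$ denotes constants depending only on $M$ and $a$, and $m$ is large in terms of $f_0$.

Let $x(\zeta)$ be the point of $M$ nearest to $f_0(\zeta)$. Let $\sigma(\zeta)$ be the antilinear involution fixing $T_{x(\zeta)}M$, and put $p=\frac12(1-\sigma)$. We first construct a right inverse, of norm at most $K$, for the operator $h\mapsto p(h/B)$. Its domain is the space of holomorphic $h$ with $h(0)=0$, and its target is $\{y:\sigma y=-y\}$.

Choose a smooth, real, even function $\kappa$ which equals $1$ on $[-\frac14,\frac14]$ and has support in $[-\frac12,\frac12]$. Let $T_0$ and $T_\pm$ multiply the $k$th Fourier coefficient by
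$$\kappa(k/m)\qquad\text{and}\qquad(1-\kappa(k/m))\,\mathbf 1_{\pm k>0}$$
respectively. In the rescaled variable these are fixed multipliers of order zero, so they are uniformly bounded.

The derivatives of their symbols lie in $C_c^\infty(\mathbf R)$, and so have integrable Fourier transforms. Hence the commutator of any of them with $\zeta^j$ has norm $O((1+|j|)^2/m)$. Expanding the coefficients of $\sigma$ in Fourier series, we obtain
$$\sigma T_0=T_0\sigma+o(1),\qquad\sigma T_+=T_-\sigma+o(1)\qquad(m\to\infty). \tag{8.3}$$

Set
$$\mu=1+\frac a{1-a^2}(B-\bar B).$$
Then $\operatorname{Re}\mu=1$. Moreover,
$$\mu B=B+\frac a{1-a^2}(B^2-1)$$
is a holomorphic function of $\zeta^m$ which vanishes at $0$. The frequencies of $T_0y$ lie in $[-m/2,m/2]$. Therefore
$$Qy=\mu B\,T_0y+2B\,T_+y$$
is holomorphic on $\Delta$ and vanishes at $0$, and $\|Q\|\le K$. If $\sigma y=-y$, then (8.3) gives
$$p(Qy/B)=(\operatorname{Re}\mu)\,T_0y+T_+y+T_-y+o(1)\|y\|=y+o(1)\|y\|.$$
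A Neumann series now yields an exact right inverse $Q'$ with $\|Q'\|\le K$.

Near each $x\in M$, write $M$ as a graph over $T_xM$ in the direction $iT_xM$. This gives a smooth map $\rho(x,z)\in iT_xM$, defined for small $z$, which vanishes exactly when $x+z\in M$. Its linear part in $z$ is the projection onto $iT_xM$. Put
$$F(h)=\rho(x,\,f_0-x+h/B).$$
For large $m$ we have $\|x\|\le K$ and $\|f_0-x\|\le2\delta$. Hence, for small $\|h\|$,
$$\|F(0)\|\le K\delta,\qquad\|DF(h)\,\dot h-p(\dot h/B)\|\le K(\delta+\|h\|)\,\|\dot h\| .$$
If $\delta$ is small in terms of these constants, the map $y\mapsto y-F(Q'y)$ is a contraction of a ball of radius $O(\delta)$. Its fixed point $y$ gives the solution $h=Q'y$. ∎

**Proof of Theorem 8.1.** In both formulas, the left side is at most the right side by the Poisson–Jensen formula. For the reverse inequalities we may assume that the left side is finite. Fix $a<1$.

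Choose $z$ over $x$ with $|z|=1/C_M(x)$. It lies in the polynomial hull of $S(M)$. Since $M$ is connected, [DF, Thm. 5.1] provides holomorphic discs $F_0$ in $\mathbf C^{n+1}$ with $F_0(0)=z$ and with $F_0(\mathbf T)$ arbitrarily near $S(M)$. After a dilation of the variable, they are smooth on $\overline\Delta$.

The manifold $S(M)$ is totally real of dimension $n+1$, so Proposition 8.2 applies to it. The resulting holomorphic map $F=BF_0+h$ satisfies $F(0)=az$ and $F(\mathbf T)\subset S(M)$. It defines a disc $f=[F]$ attached to $M$ with center $x$. Jensen's formula for $\log|F|$ gives
$$\int_\Delta\log\frac1{|\zeta|}\,f^*\omega\le-\log|F(0)|=\log C_M(x)-\log a .$$
Letting $a\to1$ proves (8.1).

For (8.2) we use [DF, Thm. 4.1], which is based on [LS]. It provides discs $f_0$ in $\mathbf P^n$ with center $x$, with boundaries arbitrarily near $M$, and with pole sums arbitrarily near $V_M(x)$. Again we may take them smooth on $\overline\Delta$.

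By Proposition 8.2, the disc $f=f_0+h/B$ is attached to $M$, and its center is $x$. Its new poles lie among the $m$ zeros of $B$, which together contribute $-\log a$ to the sum. Letting $a\to1$ proves (8.2). ∎
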